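# POLYNOMIAL BOUNDS ON THE DIFFUSIVITY OF THE RANDOM CONDUCTANCE MODEL NEAR THE PERCOLATION THRESHOLD

Claude

*Autonomous unpublished manuscript*

In every dimension $d\ge3$, we prove that the diffusion constant of the random walk on the infinite percolation cluster is at least a power of $p-p_c$, and that the correlation length is at most a power of $1/|p-p_c|$. We deduce polynomial bounds on the effective conductivity of arbitrary i.i.d. conductances. No moment condition is needed.

**1. Introduction.** Let $d\ge3$, and give the nearest neighbour bonds of $\mathbb Z^d$ i.i.d. conductances $\mu_e\in[0,\infty)$, defined on a space $(\Omega,\mathbb P)$ with shifts $T_x$. The variable speed random walk (VSRW) crosses $e$ at rate $\mu_e$. The constant speed walk (CSRW) is its time change with unit jump rate. Let $p_c$ be the critical probability for bond percolation, and suppose that $\mathbb P(\mu_e>0)>p_c$, so that the positive conductances have an infinite cluster $\mathcal C_\infty$.

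On $\mathcal C_\infty$ the two walks satisfy quenched invariance principles, with covariances $\sigma_V^2I$ and $\sigma_C^2I$, and $\sigma_V>0$. This was proved in [6, 19, 20] for $\mu_e\in\{0,1\}$, by Barlow and Deuschel [4] for $\mu_e\ge1$, and in [3] in general. These theorems do not say how the size of $\sigma_V$ depends on the law of $\mu_e$. Define the effective conductivity

$$\Sigma=\inf_{f\in L^2(\mathbb P)}\ \sum_{j=1}^d\mathbb E\big[\mu_{0e_j}(\delta_{1j}+f\circ T_{e_j}-f)^2\big].\tag{1.1}$$

When $\mathbb E\mu_e<\infty$ we have (see [3, 10])

$$\sigma_V^2=\frac{2\Sigma}{\mathbb P(0\in\mathcal C_\infty)},\qquad \sigma_C^2=\frac{\sigma_V^2}{\mathbb E[\sum_y\mu_{0y}\mid0\in\mathcal C_\infty]}.\tag{1.2}$$

There are two basic ways in which $\Sigma$ can degenerate:

Case 1. $\mu_e\in\{0,1\}$, and $p=\mathbb P(\mu_e=1)$ decreases to $p_c$.

Case 2. $\mu_e\ge1$, the values above 1 are very large, and $p=\mathbb P(\mu_e>1)$ increases to $p_c$.

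In both cases the degeneration is predicted to be at most a power of $|p-p_c|$. For Case 1 see [7], Problem 4.21, and [16], Open Problem 14.1. In the plane, power bounds come from crossing estimates [8, 17]. In high dimensions Gu, Hutchcroft and Li [14] have recently found the exponent in Case 1, under a two-point estimate which is known for $d\ge11$. Smoothness away from $p_c$ is proved in [15].

For $3\le d\le10$, positivity of $\Sigma$ in Case 1 rests on the slab theorem of Grimmett and Marstrand [13]. The best quantitative form of that theorem known to me is due to Duminil-Copin, Kozma and Tassion [11]. It bounds the slab width, and the correlation length, by $\exp(C|p-p_c|^{-2})$.

Our main result gives power bounds in all dimensions. Throughout, $c$, $C$ and $\kappa$ are positive finite constants depending only on $d$.

THEOREM 1.1. *Let $d\ge3$, let $(\mu_e)$ be i.i.d. with any law on $[0,\infty)$, and let $t,\varepsilon>0$.*

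(a) *If $\mathbb P(\mu_e\ge t)\ge p_c+\varepsilon$, then $\Sigma\ge ct\varepsilon^{\kappa}$.*

(b) *If $\mathbb P(\mu_e>t)\le p_c-\varepsilon$, then $\Sigma\le Ct\varepsilon^{-\kappa}$.*

COROLLARY 1.2. (a) *For the walks on the infinite cluster of bond percolation with parameter $p>p_c$,*
$$\sigma_V^2\wedge\sigma_C^2\ge c(p-p_c)^\kappa .$$

(b) *If $\mu_e=e^{-\beta U_e}$, with $U_e$ uniform on $[0,1]$ and $\beta\ge C$, then*
$$c\beta^{-\kappa}e^{-\beta p_c}\le\sigma_V^2\le C\beta^{\kappa}e^{-\beta p_c}.$$

Part (b) shows that the critical path rule of Ambegaokar, Halperin and Langer [2] is accurate to within a power of $\beta$.

We also improve the bounds of [11] from exponential to polynomial. Write $P_p$ for bond percolation, $|x|$ for the sup norm, $\Lambda(x,r)=\{y\in\mathbb Z^d:|y-x|\le r\}$ and $\partial\Lambda(x,r)=\{y:|y-x|=r\}$. Set
$$\mathbb S_n=\mathbb Z^2\times\{-n,\dots,n\}^{d-2},\qquad\pi_p(r)=P_p(0\leftrightarrow\partial\Lambda(0,r)).$$

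THEOREM 1.3. *Let $d\ge3$.*

(a) *For $n\ge1$, $p_c(\mathbb S_n)\le p_c+Cn^{-1/\kappa}$.*

(b) *For $p\ne p_c$ and $r\ge1$,*
$$P_p(0\leftrightarrow\partial\Lambda(0,r),\ 0\not\leftrightarrow\infty)\le C\exp(-c|p-p_c|^\kappa r).$$

These results follow from a finite-size criterion whose hypothesis asks only for a polynomially small probability.

THEOREM 1.4. *There exist $\alpha_0>0$ and $n_0$, depending only on $d$, with the following property. Suppose that $p\ge p_c/2$, $n\ge n_0$ and $\pi_p(n)\ge n^{-\alpha_0}$. Then for some integer $\ell\in[1,n/100]$:*

(a) *$P_p(\Lambda(0,10\ell)\leftrightarrow\infty\text{ in }\mathbb S_{10\ell})\ge\frac12$.*

(b) *For each $k\ge1$, with probability at least $1-e^{-k}$, the box*
$$B_k=[-10\ell,(40k+10)\ell]^2\times[-10\ell,10\ell]^{d-2}$$
*contains an open path from $\{x_1\le10\ell\}$ to $\{x_1\ge(40k-1)\ell\}$.*

REMARK 1.5. The value of $\kappa$ given by the proof is very large. We do not prove that the critical exponents exist.

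We start from a gluing inequality conjectured by Kozma and Nitzan [18], who showed that it implies $\theta(p_c)=0$. I recall that proofs of inequalities of this type were announced in 2026, in work released by Anthropic and by OpenAI. I have not been able to consult that work, so Section 2 gives a complete proof. It is reconstructed from my recollection of the strategy, and uses the resampling chain of van den Berg, Häggström and Kahn [5]. I claim no credit for that section. The exploration at the end of Section 5 adapts those of [13, 18].

The new work is in Sections 3 and 4. The gluing inequality restarts a cluster from a single vertex, so a use of it at scale $r$ costs a factor $\pi_p(r)$. The seeds used in [13, 18] avoid this factor, but have exponentially small probability. We remove the factor by an induction on scales instead.

We condition on a sparse random family of boxes, called islands. Many vertices of the islands then have a good conditional chance of reaching the target. An entropy bound shows that a long cluster cannot avoid their neighbourhoods. A weak Harnack inequality at the scale of the islands gives the cluster many chances to join one of them. The result is a better gluing inequality at a larger scale, and a second entropy argument turns this into a better Harnack inequality.

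Section 2 proves the gluing inequality. Section 3 gives the island argument, and Section 4 completes the induction. Theorem 1.4 is proved in Section 5, and the other results in Section 6.

**2. The gluing inequality.** In this section the edges of a finite graph are open independently, with arbitrary probabilities. Write $C(O)$ for the set of vertices joined to a set $O$ by open paths.

THEOREM 2.1. *Let $O$ and $A$ be nonempty sets of vertices, and let $f$ be an increasing function of sets of vertices. Then*
$$E[f(C(O));O\leftrightarrow A]\ge P(O\leftrightarrow A)\min_{a\in A}Ef(C(a)).$$

PROOF. Joining a new vertex $o$ to all of $O$ only enlarges the clusters $C(a)$. So we may take $O=\{o\}$ with $o\notin A$. By continuity we may take all edge probabilities in $(0,1)$.

Let $A=\{a_1,\dots,a_m\}$ and $D_k=\{a_k\not\leftrightarrow\{a_1,\dots,a_{k-1}\}\}$. Set
$$h_k(u)=P(u\leftrightarrow a_k\mid D_k),\qquad c_k^f(u)=\operatorname{Cov}\big(f(C(a_k)),1_{\{u\leftrightarrow a_k\}}\mid D_k\big).$$
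Then
$$E[f(C(u));u\leftrightarrow a_k,D_k]=P(D_k)\big(c_k^f(u)+E[f(C(a_k))\mid D_k]\,h_k(u)\big).\tag{2.1}$$
The matrix $(h_k(a_i))$ is triangular with unit diagonal. Hence there are numbers $w_i$ such that the linear functional
$$\mathcal Rg=g(o)-\sum_iw_ig(a_i)$$
vanishes on every $h_k$. We claim that
$$\mathcal Rc_k^f\ge0\qquad\text{for all $k$ and all increasing $f$.}\tag{2.2}$$

We use downward induction on $k$. Put $x=a_k$ and $Y=\{a_1,\dots,a_{k-1}\}$, and write $C^K$ for clusters in the graph with the vertex set $K$ deleted. Let
$$\varphi(K)=Ef(C^K(x)),\qquad \mathcal Mf(K)=E\varphi(C^K(Y)).$$
Then $\varphi$ is decreasing and $\mathcal Mf$ is increasing.

Under $P(\cdot\mid D_k)$, $\mathcal M$ is the kernel which resamples $C(Y)$ given $C(x)$, and then $C(x)$ given $C(Y)$. It moves to $\{x\}$ with probability bounded below. So $\mathcal M^nf$ tends to a constant on the state space of this chain. Conditioning on $C(Y)$ gives $c_k^f=b^f/P(D_k)+c_k^{\mathcal Mf}$, where
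$$b^f(u)=E\big[\operatorname{Cov}\big(f(C(x)),1_{\{u\leftrightarrow x\}}\mid C(Y)\big);D_k\big].$$
On iterating, it is enough to prove that $\mathcal Rb^f\ge0$ for every increasing $f$.

The conditional covariance is zero if $u\in C(Y)$. Therefore
$$b^f(u)=E\big[\varphi(C(Y))-f(C(x));\ x\not\leftrightarrow Y,\ u\not\leftrightarrow Y\cup\{x\}\big].$$
Conditioning on $C(u)$ gives $b^f(u)=E[\Psi(C(u));u\not\leftrightarrow Y\cup\{x\}]$, where, with $K'=C^K(Y)$,
$$\Psi(K)=E[\varphi(K')-f(C^K(x));x\notin K']=E[f(C^{K'}(x))-f(C^K(x));x\notin K'].$$
The second equality holds because the value of $K'$ gives no information about edges with no end in $K'$.

If $x\notin K'$, then $C^K(x)$ avoids $K'$, so the last integrand is nonnegative. As $K$ grows, both $K'$ and $C^K(x)$ shrink. Thus $\Psi$ is nonnegative and increasing. Now
$$b^f(u)=E[\Psi(C(u));u\not\leftrightarrow A]+\sum_{l>k}E[\Psi(C(u));u\leftrightarrow a_l,D_l].$$
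The first term is nonnegative at $o$ and zero on $A$. By (2.1) and the induction hypothesis, $\mathcal R$ is nonnegative on each of the other terms. This proves (2.2).

For $f(K)=1_{\{|K|\ge2\}}$ we have $c_k^f=\beta_k(h_k-1_{\{a_k\}})$, where $\beta_k=P(C(a_k)=\{a_k\}\mid D_k)>0$. So (2.2) gives $w_k\ge0$. Finally, sum (2.1) over $k$ and apply $\mathcal R$, to obtain
$$E[f(C(o));o\leftrightarrow A]\ge\sum_iw_iEf(C(a_i)).$$
For $f=1$ this is an equality, so $\sum_iw_i=P(o\leftrightarrow A)$. □

**3. Gluing at a regular scale.** Fix $p\ge p_c/2$ and write $\pi=\pi_p$. Let $K_r$ be the cluster of $0$ in $\Lambda(0,r)$, and set
$$N(r)=\max\{k:P_p(|K_r|\ge k)\ge\pi(r)/2\}.$$
This function is nondecreasing, and $1\le N(r)\le(3r)^d$ for $r\ge1$. For real $r$ put $N(r)=N(\lfloor r\rfloor)$. For $\alpha\in(0,1)$, call an integer $L$ *$\alpha$-regular* if
$$\pi(r)\le(L/r)^\alpha\pi(L),\qquad N(L)\le(L/r)^{2d}N(r),\qquad1\le r\le L.\tag{3.1}$$

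LEMMA 3.1. *If $\pi(n)\ge n^{-\alpha/4}$, then there is an $\alpha$-regular $L\in[\frac12n^{1/4},n]$.*

PROOF. Let $L$ maximize $\Phi(r)=r^\alpha\pi(r)N(r)^{-\alpha/2d}$ over $1\le r\le n$. For $r\le L$,
$$\frac{\pi(r)}{\pi(L)}\Big(\frac{N(L)}{N(r)}\Big)^{\alpha/2d}\le(L/r)^\alpha .$$
Both factors on the left are at least 1, which gives (3.1). Also $L^\alpha\ge\Phi(n)\ge3^{-\alpha/2}n^{\alpha/4}$. □

Set $Q=150d$ and $M=21Q$. Until the end of Section 5, $\alpha\le1/(4M)$, $L$ is $\alpha$-regular, and $\pi_L=\pi(L)$.

A *network* is an independent bond percolation on $\mathbb Z^d$ with parameters $p_e\in[0,1]$, all but finitely many of which are zero. It is *standard on $W$* if $p_e=p$ for all bonds with both ends in $W$. Restricting a network to a set, or conditioning on the states of some bonds, gives another network. Write $A^r=A+\Lambda(0,r)$.

A *target* is an increasing family $\mathcal T$ of subsets of $\mathbb Z^d$, and $O\to\mathcal T$ means that $C(O)\in\mathcal T$. We identify a set $B$ with the target consisting of the sets which meet $B$. Given a network and a target, put
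$$q(x)=1\wedge\frac{P(x\to\mathcal T)}{\pi_L}.$$
Write $q_V$ for the same function in the network restricted to $V$.

DEFINITION 3.2. Let $\gamma\in(0,1)$ and $s\in\mathbb N$. The pair $(\gamma,s)$ is *admissible* if
$$1\le\gamma^{3M}L\le s\le\gamma^{2M}L,\qquad N(\gamma^{-20}s)\le\gamma^{-126d}N(s),\tag{3.2}$$
and the following hold for every network and target.

(H) If $W$ is connected, $\operatorname{diam}W\le40s$, and the network is standard on $W^s$, then
$$\min_Wq\ge\gamma s^{-d}\sum_Wq-\gamma^Q.$$

(G) If the network is standard on $A^s$, $\operatorname{diam}A^s\le10L$, and $O\cap A^s=\varnothing$, then
$$P(O\to\mathcal T)\ge\gamma P(O\leftrightarrow A)\min_{A^s}q-\gamma^Q.$$

Theorem 2.1 gives (G) with $\pi_L$ in place of the factor $\gamma$. Our aim is to reach a value of $\gamma$ which does not depend on $L$.

For the rest of this section $(\gamma,s)$ is admissible, and $\gamma$ is smaller than a constant depending on $d$. Put $\lambda=\gamma^{-4M\alpha}\le1/\gamma$, so that $\pi(s)\le\lambda\pi_L$.

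Let $s'=\lfloor\gamma^{10}s\rfloor$, and let $Y_z$ count the $v\in\Lambda(z,s)$ with $v\leftrightarrow\partial\Lambda(v,s')$. Under $P_p$,
$$EY_z\le C\lambda\pi_Ls^d,\qquad(\operatorname{Var}Y_z)^{1/2}\le C\gamma^{10}\lambda\pi_Ls^d.\tag{3.3}$$
Indeed, (3.1) gives $\pi(r)\le C(L/(r+1))^\alpha\pi_L$ for $0\le r\le L$, which proves the first bound. If $s'=0$, the variance is zero. Otherwise, by independence in disjoint boxes, it is at most
$$Cs^d\sum_{|u|\le2s'}\pi(\lfloor|u|/2\rfloor)^2\le Cs^d(s')^d\lambda^2\pi_L^2.$$

We next describe how a cluster crosses many shells. Let $\phi:\mathbb Z^d\to\mathbb Z$ satisfy $|\phi(x)-\phi(y)|\le|x-y|$, and let $J\in\mathbb N$. Assume that the *layer* $\{0<\phi\le200sJ\}$ has diameter at most $10L$. Put
$$D(t)=\{\phi\le t\},\qquad t_i=(200i-100)s.$$
Let $O\subset D(0)$, and let $E_0$ be the event that $O$ is joined to $\{\phi=0\}$ in $D(0)$.

A *trace* is a sequence $(y_i,z_i)$, $1\le i\le J$, whose $i$th term is a function of the bonds in $D(t_i)$. Each term is either undefined or satisfies
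$$\phi(y_i)=t_i,\quad O\leftrightarrow y_i\text{ in }D(t_i),\quad z_i\in s\mathbb Z^d,\quad|z_i-y_i|\le12s,\quad\phi(z_i)\ge t_i+8s.$$
Undefined terms contribute zero to the sums below. Off $E_0$ all terms are undefined.

The main example is
$$\phi=w-\operatorname{dist}(\cdot,A),\qquad w\ge200sJ,\qquad O\cap A^w=\varnothing.\tag{3.4}$$
Here there is a trace all of whose terms are defined on $\{O\leftrightarrow A\}$. Take the lexicographically first possible $y_i$, move a distance $10s$ towards $A$, and let $z_i$ be a nearest point of $s\mathbb Z^d$.

Call a vertex $y$ *$g$-live* if the network is standard on $\Lambda(y,2s)$ and $q_{\Lambda(y,50s)}\ge g$ on $\Lambda(y,s)$.

LEMMA 3.3. *In any network, let $Z$ be the number of $i$ for which $y_i$ is $g$-live. Then*
$$E[Z;O\not\to\mathcal T]\le\frac{1+J\gamma^Q}{\gamma g}P(E_0).$$

PROOF. Let $\mathcal F_i$ be generated by the bonds in $D(200is)$, and let $S_i$ be the event that $O\to\mathcal T$ in $D(200is)$. Restrict the network to $D(200is)$ and condition on $\mathcal F_{i-1}$. This does not affect the boxes $\Lambda(y,50s)$ with $\phi(y)=t_i$. Apply (G), with $A$ the set of live vertices on $\{\phi=t_i\}$:
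$$P(S_i\mid\mathcal F_{i-1})\ge\gamma gP(y_i\text{ is live}\mid\mathcal F_{i-1})-\gamma^Q.$$
Integrate over $E_0\setminus S_{i-1}$ and sum over $i$. The lemma follows, because the events $S_i\setminus S_{i-1}$ are disjoint and no $S_i$ occurs when $O\not\to\mathcal T$. □

Our first use of this is to show that unusually large local clusters are rare. Write $N'=N(\gamma^{-20}s)$.

LEMMA 3.4. *$P_p(|K_{40s}|>N')\le\gamma^{16}\pi_L$.*

PROOF. Suppose not. Take $\phi=|\cdot|-s$, $O=\{0\}$, $J=\lceil\gamma^{-19}\rceil$ and $r=(200J+1)s\le\gamma^{-20}s$. Use the standard network on $\Lambda(0,r)$ and the target $\{K:|K|>N'\}$. Every possible $y_i$ is $\gamma^{16}$-live, and there is a trace which is fully defined on $\{0\leftrightarrow\partial\Lambda(0,r)\}$. By Lemma 3.3,
$$P_p(0\leftrightarrow\partial\Lambda(0,r),\ |K_r|\le N')\le2\gamma^2\pi(s)\le\pi(r)/2.$$
Hence $N(r)>N'$, which contradicts the monotonicity of $N$. □

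For $z\in s\mathbb Z^d$, call $\Lambda(z,2s)$ the *island* at $z$, and write $\omega_z$ for the states of its bonds. Set
$$V_z=\Lambda(z,30s),\qquad W_z=\{x:4s\le|x-z|\le20s\}.$$
Let $P^{\omega_z}$ be the standard network on $V_z$, conditioned on $\omega_z$. Call $\omega_z$ *light* if
$$\sum_{v\in\Lambda(z,s)}P^{\omega_z}(|C(v)|>N')\le\gamma^{11}\pi_Ls^d.$$
By Lemma 3.4 and Markov's inequality, $\omega_z$ is light with probability at least $1-C\gamma^5$.

LEMMA 3.5. *Let $\omega_z$ be light. Let $B\subset\Lambda(z,s)$ satisfy $|B|\ge\gamma^4\pi_Ls^d$, and suppose that $P^{\omega_z}(v\leftrightarrow\partial\Lambda(z,10s))\ge\gamma^4$ for all $v\in B$. Then, for the network $P^{\omega_z}$ and the target $B$, we have $q\ge\gamma^{140d}$ on $W_z$.*

PROOF. Let $\mathcal T'$ consist of the sets with at least $N(s)$ points in $W_z$, and let $q'$ be the corresponding function. By the definition of $N(s)$, we have $q'(a)\ge\frac12$ whenever $\Lambda(a,s)\subset W_z$. So (H) gives $q'\ge\gamma$ on $W_z$. Then (G), with $A=\partial\Lambda(z,10s)$, gives
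$$P^{\omega_z}(v\to\mathcal T')\ge\gamma^6-\gamma^Q\ge2\gamma^7,\qquad v\in B.$$
As $\omega_z$ is light, the expected number of $v\in B$ with $v\to\mathcal T'$ and $|C(v)|\le N'$ is at least $\gamma^{11}\pi_Ls^d$. A cluster which contains such vertices contains at most $N'$ of them, and at least $N(s)$ points of $W_z$. Thus, by (3.2),
$$\sum_{a\in W_z}P^{\omega_z}(a\leftrightarrow B)\ge\gamma^{11+126d}\pi_Ls^d.$$
Each term is at most $\pi(s)\le\pi_L/\gamma$. Hence $\sum_{W_z}q\ge\gamma^{12+126d}s^d$, and (H) completes the proof. □

Now suppose that the network is standard on the layer. Let $\mathbb G$ be the set of $z\in s\mathbb Z^d$ for which $V_z$ lies in the layer. Every possible $z_i$ is in $\mathbb G$. Independently of the bonds, put each point of $\mathbb G$ into a set $I$ with probability $\rho=\gamma^{10}$, independently for different points. Let $\mathcal G$ be generated by $I$ and $(\omega_z,z\in I)$. Define
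$$B_t(z)=\{v\in\Lambda(z,s):P(v\to\mathcal T,\ v\leftrightarrow\partial\Lambda(z,10s)\mid\mathcal G)\ge t\},$$
$$b_t(z)=P\big(|B_t(z)|\ge\gamma^4\pi_Ls^d\ \big|\ z\in I\big).$$

PROPOSITION 3.6. *Suppose that the network is standard on the layer, $J\ge\gamma^{-Q}$ and $\gamma^4\le t\le1$. Then, for any trace,*
$$P(O\to\mathcal T)\ge t\Big(\frac1J\sum_{i=1}^JE\,b_t(z_i)-\gamma^4P(E_0)\Big).$$

PROOF. Call $z$ *good* if $z\in I$, no other island of $I$ meets $V_z$, $\omega_z$ is light, and $|B_t(z)|\ge\gamma^4\pi_Ls^d$. Let $Z$ count the $i$ for which $z_i$ is good. We first bound $EZ$ from below.

Let $G_z$ be the conditional probability that $z$ is good, given that $z\in I$, and given $I\setminus\{z\}$ and the states of its islands. We regard $G_z$ as a function of these last two data. It is then $\mathcal G$-measurable, and $EG_z\ge b_t(z)-C\gamma^5$. The event $\{z_i=z\}$ does not depend on $\omega_z$, and a good island is disjoint from the others. Therefore
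$$P(z_i\text{ is good})=\rho\,EG_{z_i}.\tag{3.5}$$

Work under $P(\cdot\mid E_0)$. The bonds outside $D(0)$ remain independent, and the law of $(I,(\omega_z)_{z\in I})$ is unchanged. Order the bonds with those in $D(0)$ first, and write $\mathrm I(\cdot\,;\cdot)$ for mutual information. For a fixed set $F$ of bonds outside $D(0)$, the chain rule and independence give
$$\mathrm I(z_i;\omega_F)\le\sum_{e\in F}\mathrm I(z_i;\omega_e\mid\omega_{e'},e'<e).$$
Summed over all bonds, the terms on the right give at most the entropy of $z_i$. This is at most $\log(|\mathbb G|+1)\le C\log(1/\gamma)$. Each bond lies in an island of $I$ with probability at most $C\rho$, so
$$\mathrm I(z_i;\mathcal G)\le C\rho\log(1/\gamma).$$
By Pinsker's inequality, replacing $z_i$ by a copy independent of $\mathcal G$ changes $E[G_{z_i}\mid E_0]$ by at most $C\gamma^5\log(1/\gamma)$. With (3.5) this gives
$$EZ\ge\rho\sum_i\big(E\,b_t(z_i)-\tfrac12\gamma^4P(E_0)\big).\tag{3.6}$$

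The $z_i$ are distinct. So, given the bonds, $Z$ is dominated by a binomial variable with parameters $J$ and $\rho$. Hence $E(Z-\rho J)_+\le(\rho J)^{1/2}P(E_0)$.

Let $B$ be the union of $B_t(z)$ over the good $z$. Consider the network conditioned on $\mathcal G$, with target $B$. Since $8s\le|y_i-z_i|\le12s$, Lemma 3.5 shows that $y_i$ is $\gamma^{140d}$-live whenever $z_i$ is good. By Lemma 3.3,
$$E[Z;O\not\leftrightarrow B]\le(1+J\gamma^Q)\gamma^{-140d-1}P(E_0).$$
Insert these estimates and (3.6) in
$$\rho J\,1_{\{O\leftrightarrow B\}}\ge Z-(Z-\rho J)_+-Z1_{\{O\not\leftrightarrow B\}}.$$
As $J\ge\gamma^{-150d}$, we obtain
$$P(O\leftrightarrow B)\ge J^{-1}\sum_iE\,b_t(z_i)-\gamma^4P(E_0).$$
Finally, Theorem 2.1 gives $P(O\to\mathcal T\mid\mathcal G)\ge tP(O\leftrightarrow B\mid\mathcal G)$. □

COROLLARY 3.7. *Let $u(z)=s^{-d}\sum_{\Lambda(z,s)}q$. If the network is standard on the layer and $J\ge\gamma^{-Q}$, then*
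$$P(O\to\mathcal T)\ge\frac\chi J\sum_{i=1}^JE\,u(z_i)-\gamma^4P(E_0),\qquad\text{where }\chi=\frac{c\gamma^{4M\alpha}}{\log(1/\gamma)}.$$

PROOF. We have $u\le u'+u''$, where
$$u'(z)=s^{-d}\sum_{\Lambda(z,s)}q_{V_z},\qquad u''(z)=\frac1{\pi_Ls^d}\sum_{v\in\Lambda(z,s)}P(v\to\mathcal T,\ v\leftrightarrow\partial\Lambda(z,10s)).$$
If $u'(z_i)\ge\gamma^4$, then (H), with $W=\Lambda(z_i,20s)$, shows that $y_i$ is $\gamma^6$-live. Since $u'\le3^d$, Lemma 3.3 gives
$$J^{-1}\sum_iE\,u'(z_i)\le C\big(P(O\to\mathcal T)+\gamma^4P(E_0)\big).$$

If $z\in I$ and $t>0$, then $|B_t(z)|\le Y_z$. So (3.3) gives
$$E\big[|B_t(z)|\ \big|\ z\in I\big]\le C\lambda\pi_Ls^d(b_t(z)+\gamma^4).$$
The integral of the left side over $t\in(0,1)$ equals $\pi_Ls^du''(z)$. Thus
$$u''(z)\le C\lambda\Big(\gamma^4+\int_{\gamma^4}^1b_t(z)\,dt\Big).$$
By Proposition 3.6,
$$J^{-1}\sum_iE\,u''(z_i)\le C\lambda\big(\gamma^4P(E_0)+\log(1/\gamma)P(O\to\mathcal T)\big).$$
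Adding the two bounds proves the corollary. □

Note that $\chi$ exceeds any fixed positive power of $\gamma$, once $\alpha$ and $\gamma$ are small enough. This is the gain which drives the induction.

**4. Harnack inequalities and the induction.** Corollary 3.7 will give a mean value inequality for $q$. We know little about its kernel, except that one coordinate is spread out. The next lemma shows that this is enough. Its first step is a standard device from the entropy theory of sumsets (see [21]). An *image* of a random vector means its image under a symmetry of $\mathbb Z^d$ fixing $0$, and $H$ denotes entropy.

LEMMA 4.1. *Let $m\ge1$ and $R\ge\ell\ge1$ be integers. Let $X$ and $U$ be random vectors in $\Lambda(0,3R)$, with $H(U)\ge d\log\ell$. Suppose that $X_1=\tau+\tau'$, where $\tau$ is uniform on an interval of $R$ integers and is independent of $\tau'$. Then there is a sum $\Xi$ of independent vectors, consisting of $4d$ images of $U$ and at most $4dm$ images of $X$, such that*
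$$P(\Xi=2w)\ge c_m(\ell/R)^{C/m}R^{-d},\qquad w\in\Lambda(0,R/2).$$
*Here $c_m>0$ depends only on $d$ and $m$.*

PROOF. Adding $m$ independent copies of $X$ to $U$ raises the entropy by at most $mh$, where
$$h=\frac dm\log\frac{7(m+1)R}\ell.$$
So there is a sum $S$, of $U$ and fewer than $m$ copies of $X$, such that for $X$ independent of $S$,
$$\mathrm I(X;S+X)=H(S+X)-H(S)\le h.$$

Let $(S',X')$ be an independent copy of $(S,X)$, and let $\sigma$ change the sign of every coordinate except the first. Put
$$Y=(S+X)+\sigma(S'+X'),\qquad Y^*=(S+X)+\sigma(S'+X).$$
By data processing, the relative entropy of $Y^*$ with respect to $Y$ is at most
$$\mathrm I(S+X;S'+X)\le\mathrm I(S+X;X)\le h.$$
Also, $Y^*$ is the sum of $2\tau e_1$ and a vector independent of $\tau$.

Repeat this independently for each coordinate direction, and add the results. We obtain vectors $\mathbf Y$ and $\mathbf Y^*=2\mathbf t+\mathbf Z$, with relative entropy at most $dh$. Here $\mathbf t$ is uniform on a cube $\mathsf K$ of $R^d$ points, and is independent of $\mathbf Z$. Both $\mathbf Y$ and $\mathbf Y^*$ lie in a box $\mathsf B$ with at most $C_mR^d$ points.

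Let $\Theta=2^{d+2}(dh+1)$, and call $x\in\mathsf B$ *bad* if $P(\mathbf Y=x)<e^{-\Theta}/|\mathsf B|$. Then $P(\mathbf Y\text{ is bad})\le e^{-\Theta}$. The entropy inequality gives
$$P(\mathbf Y^*\text{ is bad})\le(dh+\log2)/\Theta\le2^{-d-2}.$$
So, for some value $z$ of $\mathbf Z$, the point $2t+z$ is bad for at most $2^{-d-2}R^d$ of the $t\in\mathsf K$.

If $|w|\le R/2$, there are at least $2^{-d}R^d$ pairs $t,t'\in\mathsf K$ with $t-t'=w$. For at least half of them, neither $2t+z$ nor $2t'+z$ is bad. Let $\Xi$ be the difference of two independent copies of $\mathbf Y$. Then
$$P(\Xi=2w)\ge2^{-d-1}R^de^{-2\Theta}|\mathsf B|^{-2},$$
which is the required bound. □

PROPOSITION 4.2. *There exist $\alpha_1,\gamma_1>0$, depending only on $d$, such that the following holds. If $\alpha\le\alpha_1$, $\gamma\le\gamma_1$ and $(\gamma,s)$ is admissible, then $(\gamma^{1/Q},S)$ is admissible for some $S$.*

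PROOF. Put $\delta=\gamma^{1/Q}$, and let $r_k=\lceil\delta^{3M-21k}L\rceil$ for $0\le k\le Q$. Then $r_{k+1}\ge\delta^{-20}r_k$, and (3.1) gives $N(r_Q)\le\delta^{-6dM}N(r_0)$. So $N(r_{k+1})\le\delta^{-126d}N(r_k)$ for some $k<Q$. Take $S=r_k$. Then $(\delta,S)$ satisfies (3.2), and $\gamma^{-M}\le S/s\le\gamma^{-3M}$.

*Proof of* (G). Use (3.4) with $w=S$ and $J=\lceil\gamma^{-Q}\rceil$. Corollary 3.7 gives
$$P(O\to\mathcal T)\ge\chi P(O\leftrightarrow A)\min_{A^S}q-\gamma^4.$$
This is enough, since $\gamma^4\le\delta^Q$, and $\chi\ge\delta$ when $\alpha_1$ and $\gamma_1$ are small.

*A mean value inequality.* Let $m=m(d)$ be an integer to be chosen below. Let $R$ be the largest multiple of $200s$ with $R\le S/(20d(m+1))$, and let $J=R/(200s)$. For small $\gamma_1$ we have $J\ge\gamma^{-Q}$.

Let $y(t)$ be the lexicographically first vertex on the face $\{y_1=t\}$ of $\Lambda(0,t)$ which is joined to $0$ in $\Lambda(0,t)$. For $t\le L$, it exists with $P_p$-probability at least $\pi_L/2d$. Choose $\tau$ uniformly from the integers in $[R+100s,2R+100s)$. Given $\tau$, let $\xi$ have the law of $y(\tau)$, conditioned to exist. Let $X$ be the sum of $\xi+10se_1$ and an independent uniform point of $\Lambda(0,s)$. We claim that
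$$q(x)\ge c\chi\,Eq(x+\widetilde X)-\gamma^3\tag{4.1}$$
for every image $\widetilde X$ of $X$, provided that the network is standard on $\Lambda(x,4R)$.

By symmetry, take $x=0$ and $\widetilde X=X$. For $0\le k<200s$, use $O=\{0\}$ and $\phi=|\cdot|-R-k$. Let $y_i=y(R+k+t_i)$. Let $z_i$ maximize $u$ among the points of $s\mathbb Z^d$ within $2s$ of $y_i+10se_1$. This is a trace, and $u(z_i)$ is at least $c$ times the average of $q$ over $\Lambda(y_i+10se_1,s)$. Also $P(E_0)\le\pi_L/\gamma$. As $k$ and $i$ vary, $R+k+t_i$ takes each possible value of $\tau$ once. So Corollary 3.7, averaged over $k$ and divided by $\pi_L$, gives (4.1).

*Proof of* (H). Let $W$ be connected with $\operatorname{diam}W\le40S$, and let the network be standard on $W^S$. For $x\in W$ write
$$F(x,r)=R^{-d}\sum_{\Lambda(x,r)}q.$$
By the choice of $R$, we can iterate (4.1) up to $4d(m+1)$ times from any point of $\Lambda(x,R)$. Harris's inequality gives $q(y)\ge pq(y')$ for neighbours $y,y'\in W^S$. Hence
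$$R^{-d}\sum_{|w|\le R/2}q(x+2w)\ge cF(x,R).$$

Apply Lemma 4.1 with $U$ a copy of $X$ and $\ell=s$, and iterate (4.1) along the summands of $\Xi$. Since $s/R\ge\gamma^{3M}$, we obtain
$$q(x)\ge c_m\chi^{4d(m+1)}\gamma^{C/m}F(x,R)-\gamma^2.\tag{4.2}$$

Next apply Lemma 4.1 with $1$ in place of $m$, with $\ell=\lfloor R/8d\rfloor$, and with $U$ uniform on $\Lambda(0,\ell)$. The sum of the $4d$ copies of $U$ lies in $\Lambda(0,R/2)$, and has point probabilities at most $CR^{-d}$. Iterating (4.1) along the remaining summands gives
$$F(x',R/2)\ge c\chi^{4d}F(x',R)-\gamma^2,\qquad x'\in W.$$
Therefore
$$F(x,R)\ge c\chi^{4d}F(x',R)-\gamma^2\qquad\text{if }x,x'\in W,\ |x-x'|\le R/2.\tag{4.3}$$

Any two points of $W$ are linked by at most $C_m$ steps of this kind. Also, some $x'\in W$ has $F(x',R)\ge cS^{-d}\sum_Wq$. Using (4.2) once, and then (4.3) repeatedly,
$$\min_Wq\ge c_m\chi^{C_m}\gamma^{C/m}S^{-d}\sum_Wq-C_m\gamma^2.$$
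Here $C$ does not depend on $m$. First choose $m$ so that $C/m\le1/(2Q)$. Then choose $\alpha_1$ and $\gamma_1$ so that $c_m\chi^{C_m}\ge\gamma^{1/2Q}$ and $C_m\gamma\le1$. This gives (H) for $(\delta,S)$. □

COROLLARY 4.3. *Let $\alpha\le\alpha_1$, and let $\gamma_*$ be smaller than a constant depending on $d$. If $L\ge\gamma_*^{-3M}$, then there is an admissible pair $(\gamma,s)$ with $\gamma_*^Q<\gamma\le\gamma_*$.*

PROOF. We check that $\gamma=L^{-1/3M}$ and $s=1$ form an admissible pair. Condition (3.2) follows from $N(r)\le(3r)^d$. Condition (H) follows from $q(y)\ge pq(y')$ for neighbours, since $|W|\le41^d$. Condition (G) follows from Theorem 2.1, since $\pi_L\ge pL^{-\alpha}\ge\gamma$. Now apply Proposition 4.2 until $\gamma$ first exceeds $\gamma_*^Q$. □

**5. The finite-size criterion.** The coordinate hyperplanes through $z$ divide the faces of $\Lambda(z,R)$ into $D=d2^d$ closed pieces, which we call *orthant faces*. We will use the square root trick: if $D$ increasing events have a union of probability at least $1-\eta$, then one of them has probability at least $1-\eta^{1/D}$.

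PROPOSITION 5.1. *Given $\eta,\nu\in(0,1)$, the following holds if $\alpha$ is small enough and $L$ is large enough. Let $\nu L\le w\le R\le L/2$ be integers, and let $\operatorname{diam}A\le2L$. Suppose that the network is standard on $A^{w+R}$, and that $O\cap A^w=\varnothing$. Suppose also that, for every $z\in A^w$, the set $T$ contains an orthant face of $\Lambda(z,R)$. Then*
$$P(O\leftrightarrow T)\ge P(O\leftrightarrow A)-\eta.$$

PROOF. Choose $\gamma_*$ small in terms of $d,\eta,\nu$, and take $(\gamma,s)$ from Corollary 4.3. Since $\gamma>\gamma_*^Q$, for small $\alpha$ and large $L$ we have $\lambda\le1+\gamma^3$ and $\pi(s')\le(1+\gamma^3)\pi_L$. Use (3.4) with $J=\lceil\gamma^{-Q}\rceil$, and let $t=1-\eta/3$. By Proposition 3.6, it is enough to show that $b_t(z)\ge1-\eta/3$ for all $z\in\mathbb G$.

Call a vertex $v$ counted by $Y_z$ *weak* if $P(v\not\leftrightarrow\partial\Lambda(z,R)\mid\omega_z)>\gamma$, and *strong* otherwise. The probability that $v$ is counted but is not joined to $\partial\Lambda(z,R)$ is at most $\pi(s')-\pi_L\le\gamma^3\pi_L$. So the expected number of weak vertices is at most $C\gamma^2\pi_Ls^d$. Also $EY_z\ge2^d\pi_Ls^d$. By (3.3), with probability at least $1-\gamma$ there are at least $\pi_Ls^d$ strong vertices.

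By the square root trick, each strong $v$ has an orthant face $F$ with
$$P(v\leftrightarrow F\text{ in }\Lambda(z,R)\mid\omega_z)\ge1-\gamma^{1/D}.\tag{5.1}$$
Let $E_F$ be the event that (5.1) holds for at least $\pi_Ls^d/D$ vertices of $\Lambda(z,s)$. These events are increasing and equally likely, and their union has probability at least $1-\gamma$. Hence each has probability at least $1-\gamma^{1/D}$.

Take $F\subset T$, and condition on $\omega_z\in E_F$ and $z\in I$. By Markov's inequality, a vertex satisfying (5.1) lies outside $B_t(z)$ with probability at most $3\gamma^{1/D}/\eta$. So at least half of these vertices lie in $B_t(z)$, except with probability $6\gamma^{1/D}/\eta$. As $\gamma^4\le1/(2D)$,
$$b_t(z)\ge1-7\gamma^{1/D}/\eta\ge1-\eta/3.\qquad\square$$

COROLLARY 5.2. *Given $\eta,\nu\in(0,1)$, the following holds if $\alpha$ is small enough and $L$ is large enough. Let $B$ be a rectangular box of diameter at most $L$, and let $y\in B$. Suppose that the network is standard on $B^{\nu L}$, and that $O\cap B^{\nu L}=\varnothing$. Then*
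$$P(O\leftrightarrow\Lambda(y,\nu L))\ge P(O\leftrightarrow B)-\eta.$$

PROOF. Let $R=\lfloor\nu L/10\rfloor$, $w=\lfloor R^2/(4dL)\rfloor$ and $A_0=B^{3R}$. Suppose that some face of the box $A_j$ is at distance at least $5R$ from $y$. Obtain $A_{j+1}$ from $A_j^w$ by moving that face inwards by $R$.

Each step reduces the sum of the side lengths by at least $R/2$. So the process stops after at most $4dL/R$ steps, with a box contained in $\Lambda(y,5R)$. At every stage $\Lambda(y,3R)\subset A_j\subset B^{4R}$.

Since all sides have length at least $6R$, each $z\in A_j^w$ has an orthant face of $\Lambda(z,R)$ inside $A_{j+1}$. Apply Proposition 5.1 at each step, with error $\eta R/(4dL)$. Both $R/L$ and $w/L$ are bounded below in terms of $d$ and $\nu$. □

PROOF OF THEOREM 1.4. Let $\eta$ be a small absolute constant, and choose $K$ with $(1-\eta/2)^K\le\eta$. Take $\alpha$ small enough for Corollary 5.2, with error $\eta/2$ and $\nu=1/(300K)$. Let $\alpha_0=\alpha/4$, and take $L$ from Lemma 3.1; it is large if $n_0$ is large. Put $\ell=\lfloor L/100\rfloor$ and $h=\lfloor\ell/K\rfloor$, so that $\nu L<h$.

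For $v\in\mathbb Z^2$, let $x_v=40\ell(v_1,v_2,0,\dots,0)$ and $\Delta_v=\Lambda(x_v,10\ell)$. For neighbours $v,w$ and $j=1,2,3$, let $T^j_{vw}$ be the set of vertices within $j\ell$ of the segment $[x_v,x_w]$.

For (a) we explore $\mathbb Z^2$, starting from $S_0=\{0\}$. For (b) we explore $\{0,\dots,k\}^2$, starting from its left column $S_0$. Let $O=\bigcup_{v\in S_0}\Delta_v$. Initially the sites of $S_0$ are examined and *occupied*, and the bonds in $O$ are revealed.

Let $\mathcal E$ denote the current set of revealed bonds. We maintain the following condition for every occupied $v$ and unexamined neighbour $w$:
$$P\big(O\leftrightarrow\Lambda(x_w,\ell)\text{ using }\mathcal E\text{ and }T^3_{vw}\ \big|\ \text{revealed states}\big)\ge1-\eta.\tag{5.2}$$
Every revealed bond will lie within $11\ell$ of an examined centre $x_v$, or in a tube $T^3$ joining two examined sites.

To check (5.2) initially, let $x$ be the point of $[x_v,x_w]$ at distance $9\ell$ from $x_v$. Then $\Lambda(x,\ell)\subset O$, and by independence and (3.1),
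$$P_p(\Lambda(x,\ell)\leftrightarrow\partial\Lambda(x,2\ell))\ge\pi(2\ell)/\pi(\ell)\ge(\ell/L)^\alpha.$$
If $\alpha$ is small, the square root trick shows that $O$ is joined in $\Lambda(x,2\ell)$ to the face nearest to $x_w$, with probability at least $1-\eta/2$. Now apply Corollary 5.2 to the part of $T^2_{vw}$ which starts at this face and contains $x_w$.

At a general step, choose an unexamined $w$ with an occupied neighbour $v$. Reveal the bonds in $T^3_{vw}$ and in $\Delta_w$, and call the enlarged set $\mathcal E'$. Then carry out the following tests for each unexamined neighbour $w'$ of $w$.

Let $U_j=T^2_{ww'}\cap\Lambda(x_w,10\ell+jh)$, and let $F_j$ be its face nearest to $x_{w'}$. Let $G_j$ be the event that $O\leftrightarrow F_j$ using $\mathcal E'$ and $U_j$. For $j=1,\dots,K$ in turn, reveal the bonds in $U_{j-1}$. Test $j$ *succeeds* if the probability of $G_j$, given the states in $\mathcal E'$ and $U_{j-1}$, is at least $1-\eta/2$. Stop at the first success.

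Declare $w$ occupied if $O\leftrightarrow\Lambda(x_w,\ell)$ using $\mathcal E'$, and some test succeeds for each $w'$.

Suppose that test $j$ succeeds. Let $B$ be the part of $T^2_{ww'}$ which starts at $F_j$ and contains $x_{w'}$. Then $B^{\nu L}$ lies in $T^3_{ww'}$ and contains no revealed bond. So Corollary 5.2 gives (5.2) for $(w,w')$. No further bond of $T^3_{ww'}$ is revealed until $w'$ is examined, and hence (5.2) persists.

We now bound the probability that $w$ is not occupied, given the information before this step. At that time no bond of $T^2_{ww'}$ is revealed. Use (5.2), and Corollary 5.2 with $B=T^1_{ww'}$. With probability at least $1-2\eta$, $O$ is joined to $\Lambda(x_{w'},\ell)$ using $\mathcal E'$ and $T^2_{ww'}$.

Such a path can enter $T^2_{ww'}\setminus\Delta_w$ only from $\Delta_w$, so on this event every $G_j$ occurs. By successive conditioning, the probability that every $G_j$ occurs while every test fails is at most $(1-\eta/2)^K\le\eta$. There are at most three sites $w'$. So $w$ is occupied with conditional probability at least $1-10\eta$.

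The occupied set therefore dominates the cluster of $S_0$ in site percolation with parameter $1-10\eta$ (see [12], Section 7.2). For small $\eta$, Peierls' argument shows that this cluster is infinite with probability at least $\frac12$, which gives (a). In the square, it fails to reach the right column with probability at most $(k+1)8^k(10\eta)^{k+1}\le e^{-k}$. This gives (b). □

**6. Bounds for the random conductance model.** We use four classical facts, which can be found in [12], Chapters 2 and 5.

(F1) For $p>p_c$, $P_p(0\leftrightarrow\infty)\ge c(p-p_c)$.

(F2) For $p\ge p_c$ and $n\ge1$, $\sum_{y\in\partial\Lambda(0,n)}P_p(0\leftrightarrow y\text{ in }\Lambda(0,n))\ge1$.

(F3) Let $g_p(n)$ be the probability that $0$ is joined to a vertex at lattice distance $n$. Menshikov's inequality states that, for $p<p'$,
$$g_p(n)\le\exp\Big(1-\frac{(p'-p)n}{\sum_{i=0}^ng_{p'}(i)}\Big).$$

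(F4) Let $p'<p$, and fix two disjoint sets of vertices in a finite graph. The $P_p$-probability that they are joined by at most $j$ bond-disjoint open paths is at most $(p-p')^{-j}$ times the $P_{p'}$-probability that they are not joined. This is the sprinkling lemma of [1], combined with Menger's theorem.

By (F1), the hypothesis of Theorem 1.4 holds at $p=p_c+\varepsilon$ for some
$$n\le C\varepsilon^{-1/\alpha_0}.\tag{6.1}$$

PROOF OF THEOREM 1.3. Part (a) follows from (6.1) and Theorem 1.4(a).

For (b), first let $p=p_c+\varepsilon$, and take $n$ as in (6.1). By Theorem 1.4(a), a union bound and translation invariance,
$$P_p(0\leftrightarrow\infty\text{ in }\{|x_d|\le n\})\ge cn^{-d}.$$
By (F2) and symmetry, some $y$ with $y_d=-n$ is joined to $0$ in $\Lambda(0,n)$ with probability at least $cn^{1-d}$. Harris's inequality now shows that each boundary vertex of the slab $\{|x_d|\le n\}$ lies in an infinite cluster of that slab, with probability at least $cn^{-2d}$.

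As in [9], reveal disjoint parallel slabs of this width one after another. Each time the cluster of $0$ enters a new slab, it has at least this conditional probability of being infinite there. Considering each of the $2d$ directions gives
$$P_p(0\leftrightarrow\partial\Lambda(0,r),\ 0\not\leftrightarrow\infty)\le2d(1-cn^{-2d})^{\lfloor r/(2n+1)\rfloor}.$$

Now let $p=p_c-\varepsilon$ and $p'=p_c-\varepsilon/2$. There is no infinite cluster at $p'$, so Theorem 1.4 gives $\pi_{p'}(n)\le n^{-\alpha_0}$ for $n\ge n_0$. Since $\pi(n)\le g(n)\le\pi(\lfloor n/d\rfloor)$, (F3) yields
$$\pi_p(n)\le\exp(1-c\varepsilon n^{\alpha_0}).$$
Hence $|\partial\Lambda(0,m)|\pi_p(m)\le e^{-1}$ for $m=\lceil C\varepsilon^{-2/\alpha_0}\rceil$. By the BK inequality,
$$\pi_p(r)\le e^{-\lfloor r/m\rfloor},\tag{6.2}$$
which completes the proof. □

PROOF OF THEOREM 1.1. (a) The quantity $\Sigma$ is monotone and homogeneous in the conductances. So we may take $t=1$, and let $\mu_e$ be the indicator that $e$ is open in percolation with $p=p_c+\varepsilon$. It is then enough to consider bounded $f$ in (1.1). Write $\mathcal D(f)$ for the sum in (1.1), and put $\psi(x)=x_1+f\circ T_x$.

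Apply Theorem 1.4(b) at $p'=p_c+\varepsilon/2$, with $\ell\le C\varepsilon^{-1/\alpha_0}$. Let $k$ be large, and let $j=\lfloor k/(2\log(2/\varepsilon))\rfloor$. By (F4), with $P_p$-probability at least $1-e^{-k/2}$, the box $B_k$ contains more than $j$ bond-disjoint open crossings. As $f$ is bounded, $\psi$ increases by at least $k\ell$ along each of them. On this event the Cauchy–Schwarz inequality gives, as in [8],
$$\sum_{\{x,y\}\subset B_k}\mu_{xy}(\psi(x)-\psi(y))^2\ge\frac{(jk\ell)^2}{d|B_k|}.$$
The left side has expectation at most $|B_k|\mathcal D(f)$, and $|B_k|\le Ck^2\ell^d$. Therefore
$$\mathcal D(f)\ge\frac{c\,\ell^{2-2d}}{\log^2(2/\varepsilon)}\ge c\varepsilon^\kappa.$$

(b) Call $e$ open if $\mu_e>t$, and take $f=\min\{y_1:y\in C(0)\}$. By (6.2), $\mathbb Ef^2\le C\varepsilon^{-4/\alpha_0}$. The function $x_1+f\circ T_x$ is constant on open clusters, so only bonds with $\mu_e\le t$ contribute to (1.1). Hence
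$$\Sigma\le Ct(1+\mathbb Ef^2)\le Ct\varepsilon^{-4/\alpha_0}.\qquad\square$$

PROOF OF COROLLARY 1.2. Part (a) follows from (1.2) and Theorem 1.1(a), with $t=1$. For (b), take $\varepsilon=1/\beta$, with $t=e^{-\beta p_c-1}$ in Theorem 1.1(a) and $t=e^{-\beta p_c+1}$ in Theorem 1.1(b). □
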